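# Moment bounds and ergodicity of energy-conserving stochastic differential equations with a single damped mode

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper considers stochastic differential equations on $\mathbb R^d$ with an energy-conserving quadratic drift of Euler type, persistent additive noise, and a linear damping that reaches only some of the modes. Bedrossian, Blumenthal, Callis, and Liss proved that, for a generic nonlinearity, a stationary measure exists when fewer than $2d/3$ modes are undamped. We remove this restriction: for every $d\ge4$, one damped mode is enough. We determine exactly which damping and noise matrices generically yield moment bounds that forget the initial condition. If at least two modes are forced, the stationary measure is unique and is approached exponentially fast. If one of the forced modes is undamped, the measure gives mass $\exp(-\Theta(R^{3/2}))$ to $\{|x|\ge R\}$. The proof combines a dissipation inequality with convex gain and a rank test, at the complex eigenvectors of the nonlinearity, that identifies the trajectories escaping the damping.

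## 1. Introduction

Many finite-dimensional models of fluids have the form

$$
\mathrm dx_t=\big(B(x_t)-Ax_t\big)\,\mathrm dt+\Sigma\,\mathrm dW_t ,\tag{1.1}
$$

where $B$ is quadratic and conserves the energy $|x|^2$, the damping matrix $A$ is symmetric and positive semidefinite, and $W$ is a Brownian motion. The noise supplies energy at a constant rate. If $A$ is invertible, the energy balance alone keeps the moments bounded. If $A$ has a kernel, boundedness depends on whether the nonlinearity carries energy from the undamped modes to the damped ones quickly enough. Our aim is to decide how little damping suffices for a typical nonlinearity.

*Literature review:* Lyapunov bounds for systems with persistent noise go back to the noise-to-state stability estimates of [6]. Mateos-Núñez and Cortés [14] showed that the dissipation inequality need not be linear in the Lyapunov function. A convex gain is enough, because Jensen's inequality then closes a scalar inequality for the mean, which can be solved by comparison. They did not consider partial damping.

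Degenerate damping is studied in [7] for the Lorenz system. Bedrossian and Liss [3] obtain stationary measures for (1.1) from time-averaged lower bounds on the dissipation at high energy. They cover the case in which no nonzero conservative trajectory stays in $\ker A$, and several cases in which those that do are unstable equilibria.

The closest work is that of Bedrossian, Blumenthal, Callis, and Liss [2]. They consider nonlinearities of *Euler type*, which conserve energy and volume and vanish on the coordinate axes. They prove that a stationary measure exists for generic $B$ of this type if $\dim\ker A<2d/3$ and at least two modes are forced. They reach a single damped mode only for a modified model, in which $B$ is perturbed at discrete times. To our knowledge, the range $2d/3\le\dim\ker A\le d-1$ has remained open for (1.1) itself.

*Statement of contributions:* Our main result, Theorem 4.4, settles this problem for all $d\ge4$. It rests on two contributions.

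The first is analytic. We assume that the trajectories staying in $\ker A$ form finitely many lines of equilibria, and that the noise excites an unstable direction at each of them. We show that $\exp(\kappa|x|^{3/2})$ then satisfies, over unit time steps, a dissipation inequality with convex gain. The Jensen and comparison argument of [14] turns this into a bound for all times. We also prove exponential ergodicity and show that the exponent $3/2$ is optimal. The strategy of rescaling at high energy and escaping from unstable equilibria in logarithmic time comes from [2, 3]; see also [13]. The optimal exponent requires a polynomially small bound on the probability of not escaping, which we obtain by conditioning on all but one Gaussian coordinate of the noise.

The second contribution is algebraic, and it is what removes the threshold $2d/3$. We show that the trajectories staying in $\ker A$ can be identified by a linear observability test at the complex eigenvectors of $B$. This uses a known fact about holomorphic foliations of projective space: every invariant subvariety contains a singular point. That fact is a form of Bott's vanishing theorem [4], and it is used in [5, 11] to exclude invariant subvarieties of generic foliations. We include a proof of the version we need.

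*Organization:* Section 2 collects preliminaries. Section 3 proves the moment bounds and their consequences under two dynamical hypotheses. Section 4 verifies these hypotheses for generic nonlinearities and states the main result. Section 5 gathers our conclusions.

## 2. Preliminary notions

### 2.1. Notational conventions

We write $|\cdot|$ for the Euclidean norm, $|\cdot|_{\mathcal F}$ for the Frobenius norm, $e_1,\dots,e_d$ for the coordinate vectors, and $s_+=\max\{s,0\}$. The symbol $C$ denotes a positive constant that may change from line to line and depends only on $A$, $B$, and $\Sigma$.

For a real square matrix $L$, let $E^u(L)$ and $E^{cs}(L)$ be the real spectral subspaces of the eigenvalues with positive and nonpositive real part, respectively. The reachable space of the pair $(L,\Sigma)$ is $\mathcal C(L,\Sigma)=\sum_{k\ge0}L^k\operatorname{ran}\Sigma$, and the pair is controllable if this is the whole space. We use standard facts about Gramians, Lyapunov equations, and pole placement from [15].

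A property is *generic* in a real vector space if it holds outside the zero set of a nonzero polynomial. It then holds on an open dense set of full Lebesgue measure.

### 2.2. Partially damped stochastic differential equations

Throughout, $B:\mathbb R^d\to\mathbb R^d$ is a homogeneous quadratic map with $x^TB(x)=0$, the matrix $A$ is symmetric and positive semidefinite, and $\Sigma\in\mathbb R^{d\times n}$. We set $\sigma=1+|\Sigma|_{\mathcal F}$. The Jacobian $J(x)$ of $B$ is linear in $x$ and satisfies

$$
B(x+z)=B(x)+J(x)z+B(z),\qquad B(y')-B(y)=J\big(\tfrac{y+y'}2\big)(y'-y).\tag{2.1}
$$

The flow $\Phi_t$ of $\dot x=B(x)$ preserves the norm and is analytic in $t$.

Equation (1.1) can be solved for any continuous path $w$ in place of $W$. Indeed, $z=x-\Sigma w$ solves an ordinary differential equation, and $z^TB(x)=-(\Sigma w)^TB(x)$. Hence $\frac{\mathrm d}{\mathrm dt}|z|^2$ is at most a locally bounded multiple of $1+|z|^2$. The solution is therefore global and depends continuously on $(x_0,w)$, so (1.1) defines a Feller semigroup $\mathcal P_t$. Itô's formula gives the energy balance

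$$
|x_t|^2=|x_0|^2+|\Sigma|_{\mathcal F}^2\,t-2D_t+2M_t,\tag{2.2}
$$

where $D_t=\int_0^tx_s^TAx_s\,\mathrm ds$ and $M_t=\int_0^tx_s^T\Sigma\,\mathrm dW_s$.

**Lemma 2.1** (Bounds over unit time). *There is a random variable $\Xi\ge0$ with $\mathbb P(\Xi>\xi)\le e^{-\xi/(2\sigma^2)}$ such that*
$$\sup_{t\le1}|x_t|^2\le3(|x_0|^2+\sigma^2+\Xi).$$
*Moreover, there is $\nu_0>0$ such that $\mathbb E\,e^{\nu M_t}\le e^{C\nu^2(1+|x_0|^2)}$ for $0\le\nu\le\nu_0$ and $t\le1$.*

*Proof.* Let $N_t=2\int_0^te^{-s}\mathrm dM_s$, so that $\langle N\rangle_t\le4\sigma^2\int_0^te^{-s}|x_s|^2\mathrm ds$. By (2.2),
$$e^{-t}|x_t|^2\le|x_0|^2+\sigma^2+N_t-\tfrac1{4\sigma^2}\langle N\rangle_t .$$
Let $\Xi$ be the supremum over $t$ of the sum of the last two terms. Its tail bound is the exponential martingale inequality. For the second claim, the Cauchy–Schwarz inequality gives $\mathbb E\,e^{\nu M_t}\le(\mathbb E\,e^{2\nu^2\langle M\rangle_t})^{1/2}$, and $\langle M\rangle_t\le3\sigma^2(|x_0|^2+\sigma^2+\Xi)$. ∎

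We use two published results.

* *Harris' theorem* [8]. Let $\mathcal P$ be a Markov kernel with $\mathcal PV\le\vartheta V+b$ for some $V\ge0$ and $\vartheta<1$. Suppose that, on each sublevel set of $V$, the measures $\mathcal P(x,\cdot)$ dominate a common nonzero measure. Then $\mathcal P$ has a unique invariant probability measure $\mu$, and $\|\mathcal P^k(x,\cdot)-\mu\|_{TV}$ is at most a constant times $\varrho^k(1+V(x))$ for some $\varrho<1$.
* *Hörmander's theorem* [9, 10]. Suppose that the columns of $\Sigma$, together with their iterated brackets with one another and with the drift, span $\mathbb R^d$ at every point. Then, for $t>0$, $\mathcal P_t(x,\cdot)$ has a density that is jointly continuous in both space variables.

### 2.3. Invariant cones

We extend $B$ to $\mathbb C^d$ and consider its local flow in complex time. An *eigenvector* of $B$ is a nonzero $v\in\mathbb C^d$ with $B(v)\in\mathbb Cv$. An *invariant cone* is a set $Z\subset\mathbb C^d$ defined by homogeneous polynomial equations such that, for each $x\in Z$, one has $\Phi_t(x)\in Z$ for small $|t|$.

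The singular locus of an invariant cone is an invariant cone, because $\Phi_t$ is a local biholomorphism preserving $Z$. So is each irreducible component. Indeed, a point lying on only one component stays on it for small $|t|$, and analyticity in $t$ together with the density of such points extends this to the whole component.

## 3. Moment bounds via a dissipation inequality with convex gain

We begin with the set of states from which the conservative dynamics never meets the damping.

**Definition 3.1** (Undamped set). The *undamped set* is
$$\mathcal U=\{x\in\mathbb R^d: A\Phi_t(x)=0\text{ for all }t\in\mathbb R\}.$$

**Assumption 3.2** (Unstable and excited undamped set).

* **(H1)** The set $\mathcal U$ is $\{0\}$ or a finite union of lines through the origin.
* **(H2)** For each unit vector $v\in\mathcal U$, one has $\operatorname{ran}\Sigma\not\subset E^{cs}(J(v))$.

The flow preserves both $\mathcal U$ and the norm, so under (H1) every point of $\mathcal U$ is an equilibrium.

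**Remark 3.3** (The energy is not dissipated pointwise). On $\ker A$, the generator of (1.1) applied to $|x|^2$ equals $|\Sigma|^2_{\mathcal F}$, however large $x$ is. The pointwise criterion of [14] therefore does not apply to the energy. We instead establish a dissipation inequality over unit time steps. •

To study energies of order $R^2$, set $\epsilon=1/R$ and $y_s=\epsilon x_{\epsilon s}$. With a new Brownian motion, again called $W$,

$$
\mathrm dy_s=\big(B(y_s)-\epsilon Ay_s\big)\mathrm ds+\epsilon^{3/2}\Sigma\,\mathrm dW_s,
\qquad \int_0^Sy_s^TAy_s\,\mathrm ds=\epsilon D_{\epsilon S}.\tag{3.1}
$$

Let $\mathbb A=\{y:1/2\le|y|\le2\}$.

**Proposition 3.4** (Dissipation within logarithmic time). *Under Assumption 3.2, there are $K,c_0,\epsilon_0>0$ such that, for $\epsilon\le\epsilon_0$, $S=K\log(1/\epsilon)$, and $y_0\in\mathbb A$,*

$$
\mathbb P\Big(y_s\in\mathbb A\text{ for all }s\le S,\ \ \int_0^Sy_s^TAy_s\,\mathrm ds<c_0\Big)\le\epsilon .\tag{3.2}
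$$

*Proof.* We fix $K$ and a small $\delta\in(0,1/4)$ below, and choose $\epsilon_0$ last. The constants $C$ do not depend on $\delta$ or $\epsilon$.

*Step 1: paths that leave a neighborhood of $\mathcal U$ dissipate.* The continuous function $y\mapsto\int_0^1\Phi_s(y)^TA\Phi_s(y)\,\mathrm ds$ vanishes only on $\mathcal U$, by analyticity in $s$. It is therefore at least $2c_0$, for some $c_0=c_0(\delta)>0$, on the compact set $\{y\in\mathbb A:\operatorname{dist}(y,\mathcal U)\ge\delta\}$.

Let $G$ be the event $\sup_{s\le S}|W_s|\le\epsilon^{-1/2}$. For small $\epsilon$,
$$\mathbb P(G^c)\le2ne^{-1/(2n\epsilon S)}\le\epsilon/2 .$$
Suppose that $G$ occurs and $y$ stays in $\mathbb A$ up to time $S$. Gronwall's inequality gives $|y_{s_0+s}-\Phi_s(y_{s_0})|\le C\epsilon$ for $s\le1$ and $s_0\le S-1$. If $\operatorname{dist}(y_{s_0},\mathcal U)\ge\delta$ for one such $s_0$, the integral in (3.2) is at least $2c_0-C\epsilon\ge c_0$. It thus suffices to prove $\mathbb P(\mathcal E)\le\epsilon/2$, where

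$$
\mathcal E=G\cap\{y_s\in\mathbb A\text{ and }\operatorname{dist}(y_s,\mathcal U)<\delta\text{ for all }s\le S-1\}.
$$

Assume that $\mathcal E$ is nonempty. For small $\delta$, the $\delta$-neighborhoods of the half-lines of $\mathcal U$ are separated within $\mathbb A$. Hence $y_0$ determines a unit vector $v\in\mathcal U$ such that, on $\mathcal E$,

$$
v^Ty_s\in[1/4,2],\qquad |y_s-(v^Ty_s)v|<\delta\qquad(s\le S-1).\tag{3.3}
$$

Write $L=J(v)$ and $r_0=v^Ty_0$.

*Step 2: a direction of the noise that excites the instability.* The space $\mathcal C(L,\Sigma)$ is $L$-invariant and, by (H2), is not contained in $E^{cs}(L)$. Spectral projections are polynomials in $L$, so $\mathcal C(L,\Sigma)$ contains a nonzero vector of $E^u(L)$. The Gramian of $(r_0L,\Sigma)$ on $[0,1]$ has range $\mathcal C(L,\Sigma)$ and is continuous in $r_0\in[1/4,2]$. Consequently, there is a deterministic $u$ with $\|u\|_{L^2[0,1]}=1$ such that

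$$
\xi:=\int_0^1e^{r_0L(1-s)}\Sigma u(s)\,\mathrm ds\in E^u(L),\qquad C^{-1}\le|\xi|\le C.
$$

Extend $u$ by zero, and let $h(s)=\int_0^su$ and $\Theta=\int_0^1u^T\mathrm dW$. Then $\Theta$ is a standard normal variable, independent of $W^\perp=W-\Theta h$.

*Step 3: two solutions cannot both stay near $\mathcal U$.* Fix $W^\perp$. Suppose that the paths $W^\perp+\theta h$ and $W^\perp+\theta'h$ both belong to $\mathcal E$, with $\theta\ne\theta'$, and let $y$ and $y'$ be the corresponding solutions. By (2.1) and (3.3), the function $z=(y'-y)/(\epsilon^{3/2}(\theta'-\theta))$ satisfies

$$
\dot z=\big(r(s)L+\Delta(s)\big)z+\Sigma u(s),\qquad z(0)=0,
$$

where $r(s)=v^T(y_s+y_s')/2\in[1/4,2]$ and $\|\Delta(s)\|\le C(\delta+\epsilon)$.

Since $B$ vanishes on $\mathbb Rv$, we have $|B(y_s)|,|B(y'_s)|\le C\delta$. Together with the bound defining $G$, this gives $|r(s)-r_0|\le C(\delta+\epsilon)$ for $s\le1$. By Gronwall's inequality, $|z(1)-\xi|\le C(\delta+\epsilon)$.

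Choose $\beta>0$ smaller than every positive real part of an eigenvalue of $J(v)$, for all of the finitely many $v$. Solving Lyapunov equations for $L-\beta I$ separately on $E^u(L)$ and $E^{cs}(L)$ yields a symmetric matrix $Q$ that is positive definite on $E^u(L)$ and satisfies
$$2z^TQ(L-\beta I)z\ge|z|^2\qquad\text{for all }z.$$
For small $\delta$ and $\epsilon$, we obtain $z(1)^TQz(1)\ge C^{-1}$ and, for $1\le s\le S-1$,

$$
\frac{\mathrm d}{\mathrm ds}z^TQz\ge2\beta r(s)\,z^TQz+\big(\tfrac14-C(\delta+\epsilon)\big)|z|^2\ge2\beta r(s)\,z^TQz .
$$

Thus $|z(S-1)|\ge C^{-1}e^{\beta S/4}$. Since $|y'-y|\le4$, the choice $K=14/\beta$ gives
$$|\theta'-\theta|\le C\epsilon^{-3/2}e^{-\beta S/4}=C\epsilon^2 .$$
Given $W^\perp$, the event $\mathcal E$ therefore confines $\Theta$ to an interval of length $C\epsilon^2$. Hence $\mathbb P(\mathcal E)\le C\epsilon^2\le\epsilon/2$. ∎

For $\kappa,a\in(0,1]$, define

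$$
V(x)=\exp\big(1+\kappa|x|^{3/2}\big),\qquad \eta(m)=m\exp\big(-a(\log m)^{2/3}\big)\quad(m\ge e).
$$

With $\ell=\log m\ge1$, we have $\eta'(m)=e^{-a\ell^{2/3}}(1-\frac23a\ell^{-1/3})>0$. The derivative of this expression in $\ell$ has the sign of $-1+\frac23a\ell^{-1/3}+\frac1{3\ell}\le0$. So $\eta$ is increasing and concave, and the gain $m-\eta(m)$ in the next inequality is convex.

**Proposition 3.5** (Dissipation inequality). *Under Assumption 3.2, there are $\kappa,a\in(0,1]$ and $b>0$ such that*

$$
\mathcal P_1V-V\le-\big(V-\eta(V)\big)+b,\tag{3.4}
$$

*and $\mathcal P_tV\le V\exp\big(C(\log V)^{2/3}\big)$ for $t\le1$.*

*Proof.* By Lemma 2.1, $\mathcal P_tV$ is bounded on compact sets, uniformly in $t\le1$. It is therefore enough to consider large $R=|x_0|$.

Let $\lambda=\frac34\kappa R^{-1/2}$. Concavity of $s\mapsto s^{3/4}$ gives $V(x_t)\le V(x_0)e^{\lambda(|x_t|^2-R^2)}$. By (2.2), the Cauchy–Schwarz inequality, and Lemma 2.1,

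$$
\mathcal P_tV(x_0)\le V(x_0)\,e^{\sigma^2+C_1\kappa^2R}\,\big(\mathbb E\,e^{-4\lambda D_t}\big)^{1/2},\qquad t\le1,\tag{3.5}
$$

where $C_1$ does not depend on $\kappa$. Fix $\kappa$ so that $C_1\kappa^2\le1/(8K)$. The second claim follows from (3.5), since $D_t\ge0$.

Let $\tau$ be the first time at which $|x_t|\in\{R/2,2R\}$. The interval $[0,1]$ contains $N=\lfloor R/(K\log R)\rfloor$ consecutive blocks of length $K\log R/R$. Let $I_k$ indicate that $x/R$ stays in $\mathbb A$ throughout block $k$, and let $D^{(k)}$ be the increment of $D$ over that block. By (3.1), Proposition 3.4, and the Markov property, the conditional expectation of $I_ke^{-4\lambda D^{(k)}}$ given the past is at most
$$R^{-1}+e^{-4\lambda c_0R}\le2/R$$
for large $R$. Therefore

$$
\mathbb E\big[e^{-4\lambda D_1};\tau>1\big]\le(2/R)^N\le e^{-R/(2K)}.
$$

On $\{\tau\le1\}$, the balance (2.2) at time $\tau$ shows that $D_1>R^2/4$ or $|M_{\tau\wedge1}|\ge R^2/8$. Since $\langle M\rangle_{\tau\wedge1}\le4\sigma^2R^2$,

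$$
\mathbb E\big[e^{-4\lambda D_1};\tau\le1\big]\le e^{-\lambda R^2}+2e^{-R^2/(512\sigma^2)}\le e^{-R/(2K)}
$$

for large $R$. Substituting both bounds in (3.5) gives $\mathcal P_1V(x_0)\le V(x_0)e^{-R/(16K)}$ for large $R$. As $(\log V(x_0))^{2/3}\le2R$, we may take $a=\min\{1,1/(32K)\}$. ∎

We now apply the Jensen and comparison argument of [14] in discrete time.

**Theorem 3.6** (Moment bounds for all times). *Under Assumption 3.2, there are $\kappa,\gamma,C>0$ such that, for all $x_0\in\mathbb R^d$ and $t\ge0$,*

$$
\Big(\log\mathbb E\,e^{\kappa|x_t|^{3/2}}\Big)^{1/3}\le\big(\kappa^{1/3}|x_0|^{1/2}-\gamma t\big)_++C .\tag{3.6}
$$

*Equation (1.1) has a stationary measure, and every stationary measure $\mu$ satisfies $\int e^{\kappa|x|^{3/2}}\mathrm d\mu\le C$.*

*Proof.* Fix $s\in[0,1)$. Let $m_k=\mathbb E\,V(x_{s+k})$ and $\ell_k=(\log m_k)^{1/3}$. The second claim of Proposition 3.5 gives $\ell_0\le\kappa^{1/3}|x_0|^{1/2}+C$. By (3.4) and Jensen's inequality,

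$$
m_{k+1}\le\mathbb E\,\eta\big(V(x_{s+k})\big)+b\le\eta(m_k)+b .
$$

Choose $m_*\ge e$ such that $\eta(m)+b\le m\exp(-\frac a2(\log m)^{2/3})$ for all $m\ge m_*$. If $m_k\ge m_*$, then
$$\ell_{k+1}^3\le\ell_k^3-\tfrac a2\ell_k^2\le(\ell_k-a/6)^3 .$$
If $m_k\le m_*$, then $m_{k+1}\le\eta(m_*)+b\le m_*$. Thus $\ell_k\le\max\{\ell_0-ak/6,\ (\log m_*)^{1/3}\}$, which proves (3.6) with $\gamma=a/6$.

The laws of $x_t$ are tight, so the Krylov–Bogoliubov argument gives a stationary measure. For any stationary $\mu$ and any $N>0$,
$$\int\min\{V,N\}\,\mathrm d\mu\le\int\min\{\mathcal P_tV,N\}\,\mathrm d\mu .$$
Let $t\to\infty$, using (3.6) and the reverse Fatou lemma, and then let $N\to\infty$. ∎

Uniqueness of the stationary measure requires one more condition on the noise.

* **(H3)** There is a unit vector $q\in\operatorname{ran}\Sigma$ such that $B(q)=0$ and $(J(q),\Sigma)$ is controllable.

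**Corollary 3.7** (Exponential ergodicity). *Under (H1)–(H3), the stationary measure $\mu$ is unique and has full support. Moreover, $\|\mathcal P_t(x,\cdot)-\mu\|_{TV}\le Ce^{-t/C}V(x)$ for all $x$ and $t\ge0$.*

*Proof.* Let $f(x)=B(x)-Ax$. For a constant vector field $g$, the bracket $[q,[g,f]]$ is the constant field $J(q)g$. By (H3), Hörmander's theorem applies.

We next show that any $x_0$ can be steered arbitrarily close to any $x_1$ within one unit of time. We use large-amplitude controls, as in [1, 12]. Choose $u$ that steers the controllable affine system $\dot z=J(q)z-Aq+\Sigma u$ from $x_0$ to $x_1$ in unit time. If $x(t)=Nq+z(Nt)$ and $\dot w(t)=Nu(Nt)$, then (2.1) turns (1.1) into

$$
\dot z=J(q)z-Aq+\Sigma u+N^{-1}\big(B(z)-Az\big).
$$

For large $N$, this steers $x_0+Nq$ close to $x_1+Nq$ in time $1/N$. With $N$ fixed, steep linear pieces of $w$ realize the translations by $\pm Nq\in\operatorname{ran}\Sigma$ to any accuracy and in arbitrarily short time. Concatenating the three pieces proves the claim.

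Wiener measure has full support and the solution is continuous in $w$. Hence, for every $x$ and every nonempty open set $O$, we have $\mathcal P_t(x,O)>0$ for all $t$ in some interval. This shows that every stationary measure has full support.

The norm does not increase while $w$ is constant, so $\mathcal P_1(x,O)>0$ for every $x$ and every open ball $O$ centered at the origin. By lower semicontinuity, this probability is bounded below on compact sets. If $O$ is small enough, continuity of the density shows that the measures $\mathcal P_1(x,\cdot)$, $x\in O$, dominate a common nonzero measure. The same is then true of $\mathcal P_2(x,\cdot)$ for $x$ in any compact set.

Finally, (3.4) implies $\mathcal P_2V\le\frac14V+C$. Harris' theorem applies to $\mathcal P_2$, and the total variation distance to $\mu$ is nonincreasing in $t$. ∎

**Proposition 3.8** (The exponent $3/2$ is optimal). *Assume (H1)–(H3), and suppose that $Aq=0$. Then, for all large $R$,*

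$$
e^{-CR^{3/2}}\le\mu(|x|\ge R)\le Ce^{-\kappa R^{3/2}}.
$$

*Proof.* The upper bound follows from Theorem 3.6. For the lower bound, we use a change of measure that moves the state outward along $\mathbb Rq$.

Choose $u_0$ with $\Sigma u_0=q$, a matrix $F$ such that $H=J(q)+\Sigma F$ is Hurwitz, and a positive definite $\Lambda$ with $H^T\Lambda+\Lambda H=-I$. For a large constant $R_0$, let $\rho(t)=(\sqrt{R_0}+t/2)^2$, so that $\dot\rho=\sqrt\rho$. Define $T\le3\sqrt R$ by $\rho(T)=2R$.

Let $|x_0-R_0q|<1$ and $z_t=x_t-\rho(t)q$. For a small $\delta\le1/2$, let $\tau$ be the first time at which $|z_t|\ge\delta\rho(t)$. The process
$$u_t=(\rho Fz_t+\dot\rho\,u_0)\mathbf 1_{\{t<\tau\wedge T\}}$$
is bounded. By Girsanov's theorem, $\tilde W=W-\int u\,\mathrm dt$ is a Brownian motion under an equivalent measure $\mathbb Q$. Since $B(q)=Aq=0$, up to time $\tau\wedge T$ we have

$$
\mathrm dz=\big(\rho Hz+B(z)-Az\big)\mathrm dt+\Sigma\,\mathrm d\tilde W .
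$$

For $\delta$ small and $R_0$ large, the $\mathbb Q$-drift of $z^T\Lambda z$ is at most $-\frac\rho2|z|^2+C$. This has two consequences.

First, the drift of $z^T\Lambda z/\rho^2$ is at most $C/\rho^2$. Optional stopping gives $\mathbb Q(\tau\le T)\le C\delta^{-2}R_0^{-3/2}$, which is at most $1/2$ once $R_0$ is fixed large enough. Thus the event $\mathcal E=\{|x_T|\ge R\}$ has $\mathbb Q(\mathcal E)\ge1/2$.

Second, $\mathbb E_{\mathbb Q}\int_0^{\tau\wedge T}\rho|z|^2\mathrm dt\le C(1+T)$. Since $\rho\le2R$, the relative entropy satisfies

$$
\operatorname{Ent}(\mathbb Q\,|\,\mathbb P)=\tfrac12\mathbb E_{\mathbb Q}\int_0^T|u_t|^2\mathrm dt\le CR(1+T)\le CR^{3/2}.
$$

The entropy inequality $\mathbb Q(\mathcal E)\log(1/\mathbb P(\mathcal E))\le\operatorname{Ent}(\mathbb Q\,|\,\mathbb P)+\log2$ now yields $\mathbb P(\mathcal E)\ge e^{-CR^{3/2}}$, uniformly over $|x_0-R_0q|<1$. This ball has positive $\mu$-measure by Corollary 3.7, and stationarity of $\mu$ completes the proof. ∎

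## 4. Characterization of the undamped set

Hypothesis (H1) concerns entire trajectories of a nonlinear system. In Section 4.1 we give a sufficient condition that involves only eigenvectors of $B$ and linear algebra. In Section 4.2 we show that this condition is generic, and in Section 4.3 we draw the consequences for (1.1).

### 4.1. A rank test at the eigenvectors

For an eigenvector $v$ of $B$ with $Av=0$, consider the unobservable subspace

$$
\mathcal O_v=\{z\in\mathbb C^d: AJ(v)^kz=0\text{ for all }k\ge0\}.
$$

It contains $v$, because $J(v)v=2B(v)\in\mathbb Cv$.

**Theorem 4.1** (Rank test for the undamped set). *Suppose that $\mathcal O_v=\mathbb Cv$ for every eigenvector $v\in\mathbb C^d$ of $B$ with $Av=0$. Then (H1) holds, and the nonzero points of $\mathcal U$ are exactly the real eigenvectors in $\ker A$.*

*Proof.* Let $Z$ be the set of $x\in\mathbb C^d$ such that $A\Phi_t(x)=0$ for small $|t|$. The Taylor coefficients of $t\mapsto A\Phi_t(x)$ are homogeneous polynomials in $x$. So $Z$ is an invariant cone, and $Z\cap\mathbb R^d=\mathcal U$.

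Let $Y\ne\{0\}$ be an irreducible component of $Z$. By Lemma A.1, $Y$ contains an eigenvector $v$, say with $B(v)=cv$. Let $\mathcal T$ be the Zariski tangent space of $Y$ at $v$. Then $\dim\mathcal T\ge\dim Y$, and $A\mathcal T=0$ because $A$ vanishes on $Y$.

We claim that $J(v)\mathcal T\subset\mathcal T$. Let $f$ be a homogeneous polynomial vanishing on $Y$. By invariance, the polynomial $x\mapsto f'(x)B(x)$ also vanishes on $Y$. Differentiating it at $v$ in a direction $z\in\mathcal T$ gives

$$
0=c\,f''(v)[v,z]+f'(v)J(v)z .
$$

By Euler's identity, $f''(v)[v,z]=(\deg f-1)f'(v)z=0$. Hence $f'(v)J(v)z=0$ for every such $f$, which is the claim.

It follows that $\mathcal T\subset\mathcal O_v=\mathbb Cv$, so $Y=\mathbb Cv$. Since $Z$ has finitely many components, (H1) holds and every nonzero point of $\mathcal U$ is an eigenvector. Conversely, a real eigenvector satisfies $B(v)=0$ because $v^TB(v)=0$, so it lies in $\mathcal U$ whenever $Av=0$. ∎

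### 4.2. Generic nonlinearities of Euler type

**Definition 4.2** (Nonlinearities of Euler type [2]). Let $\mathcal B$ be the vector space of homogeneous quadratic maps $B$ with $x^TB(x)=0$, $\operatorname{div}B=0$, and $B(e_j)=0$ for all $j$.

Let $b^i_{jk}=b^i_{kj}$ be the coefficient of $x_jx_k$ in $B_i$. Then $B\in\mathcal B$ exactly when $b^i_{jk}=0$ unless $i,j,k$ are distinct, and
$$b^i_{jk}+b^j_{ik}+b^k_{ij}=0$$
for all distinct $i,j,k$.

The matrix $L_j=J(e_j)$ has entries $(L_j)_{ik}=b^i_{jk}$, so its $j$th row and column vanish. Any two of the three coefficients attached to a triple of indices can be chosen freely. Therefore, as $B$ ranges over $\mathcal B$, the restriction of $L_j$ to $e_j^\perp$ ranges over all $(d-1)\times(d-1)$ matrices with zero diagonal.

**Proposition 4.3** (Generic properties). *Let $d\ge4$. Fix a nonzero $\zeta\in\mathbb R^d$, an index $j$, and a nonzero $g\in e_j^\perp$. Each of the following properties is generic in $\mathcal B$:*

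1. *every eigenvector $v\in\mathbb C^d$ with $\zeta^Tv=0$ is a multiple of a coordinate vector;*
2. *the vectors $L_j^kg$, $k\ge0$, span $e_j^\perp$, and so do the vectors $(L_j^T)^kg$;*
3. *both $L_j$ and $-L_j$ have an eigenvalue with positive real part.*

*Proof.* For property 1, we work in the complexification $\mathcal B_{\mathbb C}$. If $v$ has exactly two nonzero coordinates $i$ and $k$, then $B(v)=v_iv_k\sum_lb^l_{ik}e_l$. This lies in $\mathbb Cv$ only if $b^l_{ik}=0$ for all $l$, which defines a proper subspace of $\mathcal B_{\mathbb C}$.

Suppose now that $v$ has at least three nonzero coordinates. For distinct $i,l,k$, the element of $\mathcal B$ whose only nonzero coefficients are $b^i_{lk}=-b^l_{ik}=1$ takes the value $v_k(v_le_i-v_ie_l)$ at $v$. These values span $\{z:v^Tz=0\}$. This hyperplane is therefore the image of the linear map $B\mapsto B(v)$. There are two cases.

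* If $v^Tv\neq0$, the condition $B(v)\in\mathbb Cv$ has codimension $d-1$ in $\mathcal B_{\mathbb C}$. The projective points $[v]$ with $\zeta^Tv=0$ form a set of dimension $d-2$.
* If $v^Tv=0$, the condition has codimension $d-2$. The projective points $[v]$ with $\zeta^Tv=v^Tv=0$ form a set of dimension $d-3$.

In both cases, the constructible set of pairs $(B,[v])$ has dimension less than $\dim\mathcal B_{\mathbb C}$. Its projection to $\mathcal B_{\mathbb C}$ thus lies in the zero set of a nonzero polynomial. The real or the imaginary part of this polynomial is nonzero on $\mathcal B$, which proves property 1.

Each assertion in property 2 says that a determinant does not vanish, so it suffices to give one matrix with zero diagonal for which it holds. Order the coordinates of $e_j^\perp$ so that the first entry $g_1$ of $g$ is nonzero. If $L$ shifts each basis vector to the next and annihilates the last, then $\det[g,Lg,\dots,L^{d-2}g]=g_1^{d-1}\ne0$. The transpose of $L$ serves for the second assertion.

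For property 3, the polynomial $\operatorname{trace}L_j^3$ is nonzero on $\mathcal B$, as the permutation matrix of a 3-cycle shows. This is where $d\ge4$ is used. Since $\operatorname{trace}L_j=0$, property 3 can fail only if all eigenvalues of $L_j$ are imaginary. In that case $\operatorname{trace}L_j^3$ is both real and imaginary, hence zero. ∎

### 4.3. Application to a single damped mode

**Theorem 4.4** (One damped mode suffices). *Let $d\ge4$. Suppose that $A\neq0$ and that no coordinate axis contained in $\ker A$ contains $\operatorname{ran}\Sigma$. Then the following hold for generic $B\in\mathcal B$.*

1. *The bound (3.6) holds, and (1.1) has a stationary measure $\mu$ with $\int e^{\kappa|x|^{3/2}}\mathrm d\mu<\infty$.*
2. *If $\operatorname{rank}\Sigma\ge2$ and $\operatorname{ran}\Sigma$ contains a coordinate vector $e_i$, then $\mu$ is unique and $\|\mathcal P_t(x,\cdot)-\mu\|_{TV}\le Ce^{-t/C}e^{\kappa|x|^{3/2}}$.*
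3. *If, in addition, $Ae_i=0$, then $C^{-1}R^{3/2}\le-\log\mu(|x|\ge R)\le CR^{3/2}$ for all large $R$.*

*Conversely, if $A=0$, or if a coordinate axis in $\ker A$ contains $\operatorname{ran}\Sigma$, then (3.6) fails for every $B\in\mathcal B$.*

*Proof.* Fix a nonzero $\zeta\in\operatorname{ran}A$. For each $j$ with $\operatorname{ran}\Sigma\not\subset\mathbb Re_j$, fix a vector of $\operatorname{ran}\Sigma$ whose projection $g_j$ onto $e_j^\perp$ is nonzero. We require property 1 of Proposition 4.3 for $\zeta$, and property 3 for all $j$. We require property 2 for the pairs $(j,g_j)$, and for the pairs $(j,\zeta)$ with $Ae_j=0$; for such $j$ one has $\zeta\in e_j^\perp$. These are finitely many generic conditions.

By property 1, the eigenvectors annihilated by $A$ are the multiples of those $e_j$ with $Ae_j=0$. For such $j$, any $z\in\mathcal O_{e_j}$ satisfies $\zeta^TL_j^kz=0$ for all $k$, so $z\in\mathbb Ce_j$ by property 2. Theorem 4.1 gives (H1) and shows that the lines of $\mathcal U$ are the coordinate axes in $\ker A$.

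Since $L_je_j=0$, property 2 also gives

$$
\mathbb Re_j+\mathcal C(L_j,\Sigma)=\mathbb R^d\qquad\text{whenever }\operatorname{ran}\Sigma\not\subset\mathbb Re_j .\tag{4.1}
$$

By property 3, each of $E^{cs}(L_j)$ and $E^{cs}(-L_j)$ is a proper $L_j$-invariant subspace containing $e_j$. If $Ae_j=0$, then (4.1) applies, so neither subspace contains $\operatorname{ran}\Sigma$. This is (H2), and part 1 follows from Theorem 3.6.

Under the assumptions of part 2, (4.1) with $j=i$ gives (H3) for $q=e_i$. Parts 2 and 3 then follow from Corollary 3.7 and Proposition 3.8.

For the converse, if $A=0$, then (2.2) gives $\mathbb E|x_t|^2\ge|x_0|^2$ for all $t$. If $Ae_j=0$ and $\operatorname{ran}\Sigma\subset\mathbb Re_j$, the solution from $x_0\in\mathbb Re_j$ is $x_0+\Sigma W_t$, and the same inequality holds. Either case contradicts (3.6) when $|x_0|$ is large. ∎

**Remark 4.5** (Diagonal damping and forcing). For diagonal $A$ and $\Sigma$, the vectors $\zeta$ and $g_j$ can be taken to be coordinate vectors, so one generic set of nonlinearities serves all such pairs. For $B$ in this set, damping any one mode and forcing any two yields a unique stationary measure. For existence, it is even enough to force a single damped mode. •

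**Remark 4.6** (The dimension cannot be lowered). Let $d=3$, $B(x)=(b_1x_2x_3,\,b_2x_1x_3,\,b_3x_1x_2)$, $A=e_3e_3^T$, and $\Sigma=I$. On the open subset of $\mathcal B$ where $b_1b_2<0$, the drift conserves $|b_2|x_1^2+|b_1|x_2^2$. The expectation of this quantity grows linearly in time, so (3.6) fails. •

**Example 4.7** (Three undamped modes out of four). Let $A=e_4e_4^T$, $\Sigma=[e_1\ e_2]$, and

$$
B(x)=\big(x_2x_3,\ \ x_1x_3-x_1x_4+x_3x_4,\ \ -2x_1x_2-x_1x_4-x_2x_4,\ \ x_1x_2+x_1x_3\big).
$$

Consider an eigenvector $v$ with $v_4=0$. If $B(v)=0$, then $v$ lies on an axis. Otherwise, rescale so that $B(v)=v$. The first three equations force $v_3=\pm1$, $v_1^2=-1/2$, and $v_2=v_1v_3$. Then $B_4(v)=-v_3/2+v_2$ has nonzero real part, which contradicts $B_4(v)=v_4=0$.

The restrictions of $L_1,L_2,L_3$ to $e_1^\perp,e_2^\perp,e_3^\perp$ are

$$
\begin{pmatrix}0&1&-1\\-2&0&-1\\1&1&0\end{pmatrix},\qquad
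\begin{pmatrix}0&1&0\\-2&0&-1\\1&0&0\end{pmatrix},\qquad
\begin{pmatrix}0&1&0\\1&0&1\\1&0&0\end{pmatrix}.
$$

Each is observable from its last coordinate and controllable from its first. The traces of their cubes are $3$, $-3$, and $3$. All three conclusions of Theorem 4.4 therefore hold for this system, although $\dim\ker A=3>2d/3$. •

## 5. Conclusions

We have shown that, in every dimension $d\ge4$, a generic nonlinearity of Euler type transfers enough energy to a single damped mode to balance persistent noise. This removes the restriction $\dim\ker A<2d/3$ of [2] without modifying the equation, and the conditions we place on $A$ and $\Sigma$ for the moment bound are necessary. We have also established exponential ergodicity and, when an undamped mode is forced, the exact order of the logarithmic tail of the stationary measure.

Our results do not cover nongeneric models whose undamped set contains higher-dimensional families of equilibria or equilibria without exponential instability. The Lorenz 96 system with one damped mode is such a model. Extending the escape estimate of Proposition 3.4 to these situations is a natural direction for future work.

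## Appendix

The following lemma is used in the proof of Theorem 4.1. The argument is Bott's [4]; see also [5, 11].

**Lemma A.1** (Invariant cones contain eigenvectors). *Every invariant cone $Z\not\subset\{0\}$ contains an eigenvector of $B$.*

*Proof.* Among the invariant cones contained in $Z$ and not contained in $\{0\}$, choose an irreducible one, $Y$, of least dimension. Its singular locus is an invariant cone of smaller dimension, so it is contained in $\{0\}$. Let $\pi$ be the projection to complex projective space. Then $X=\pi(Y\setminus\{0\})$ is a compact complex submanifold, of some dimension $k$. If $k=0$, then $Y$ is a line tangent to $B$, and we are done.

Suppose that $k\ge1$ and that $Y$ contains no eigenvector. For $x\in Y\setminus\{0\}$, let $\nu(x)$ be the component of $x$ that is Hermitian-orthogonal to $B(x)$. It is nonzero and smooth, and $\nu(cx)=c\,\nu(x)$ for $c\in\mathbb C\setminus\{0\}$. Define $(1,0)$-forms on $Y\setminus\{0\}$ by

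$$
\alpha=\frac{\nu(x)^*\,\mathrm dx}{\nu(x)^*x},\qquad \alpha_0=\frac{x^*\,\mathrm dx}{x^*x}=\partial\log|x|^2 .
$$

Both are invariant under complex scalings, and both take the value $1$ on the radial vector field $x$. Hence $\alpha-\alpha_0=\pi^*\chi$ for a smooth $(1,0)$-form $\chi$ on $X$. Also, $\bar\partial\alpha_0=\pi^*\omega$, where $\omega$ is a nonzero constant multiple of the Fubini–Study form. Thus
$$\bar\partial\alpha=\pi^*\Omega,\qquad \Omega=\omega+\bar\partial\chi .$$

By construction, $\alpha(B)=0$. Since $B$ is a holomorphic vector field tangent to $Y$, contraction with $B$ gives $\iota_B\bar\partial\alpha=-\bar\partial(\alpha(B))=0$. At every point of $X$, the $(1,1)$-form $\Omega$ is therefore annihilated by the nonzero tangent vector $\mathrm d\pi(B)$. Its top power $\Omega^k$ vanishes identically.

On the other hand, $\omega$ and $\bar\partial\chi$ are $\bar\partial$-closed, so $\Omega^k-\omega^k=\bar\partial\psi$ for some $(k,k-1)$-form $\psi$. For such a form, $\bar\partial\psi=\mathrm d\psi$. Stokes' theorem gives $\int_X\Omega^k=\int_X\omega^k\neq0$, a contradiction. ∎

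## References

[1] A. A. Agrachev and A. V. Sarychev, *Navier–Stokes equations: controllability by means of low modes forcing*, J. Math. Fluid Mech., 7 (2005).

[2] J. Bedrossian, A. Blumenthal, K. Callis, and K. Liss, *Existence of stationary measures for partially damped SDEs with generic, Euler-type nonlinearities*, arXiv preprint, 2024.

[3] J. Bedrossian and K. Liss, *Stationary measures for stochastic differential equations with degenerate damping*, Probab. Theory Related Fields, 189 (2024).

[4] R. Bott, *A residue formula for holomorphic vector-fields*, J. Differential Geom., 1 (1967).

[5] S. C. Coutinho and J. V. Pereira, *On the density of algebraic foliations without algebraic invariant sets*, J. Reine Angew. Math., 594 (2006).

[6] H. Deng, M. Krstić, and R. J. Williams, *Stabilization of stochastic nonlinear systems driven by noise of unknown covariance*, IEEE Trans. Automat. Control, 46 (2001).

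[7] J. Földes, N. E. Glatt-Holtz, and D. P. Herzog, *Sensitivity of steady states in a degenerately damped stochastic Lorenz system*, Stoch. Dyn., 21 (2021).

[8] M. Hairer and J. C. Mattingly, *Yet another look at Harris' ergodic theorem for Markov chains*, in Seminar on Stochastic Analysis, Random Fields and Applications VI, Birkhäuser, 2011.

[9] L. Hörmander, *Hypoelliptic second order differential equations*, Acta Math., 119 (1967).

[10] K. Ichihara and H. Kunita, *A classification of the second order degenerate elliptic operators and its probabilistic characterization*, Z. Wahrsch. Verw. Gebiete, 30 (1974).

[11] J.-P. Jouanolou, *Équations de Pfaff algébriques*, Lecture Notes in Math. 708, Springer, 1979.

[12] V. Jurdjevic and I. Kupka, *Polynomial control systems*, Math. Ann., 272 (1985).

[13] Y. Kifer, *The exit problem for small random perturbations of dynamical systems with a hyperbolic fixed point*, Israel J. Math., 40 (1981).

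[14] D. Mateos-Núñez and J. Cortés, *pth moment noise-to-state stability of stochastic differential equations with persistent noise*, SIAM J. Control Optim., 52 (2014), pp. 2399–2421; revised version, arXiv:1501.05008.

[15] E. D. Sontag, *Mathematical Control Theory*, 2nd ed., Springer, 1998.
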